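# A convergent series for the Weil–Petersson metric in Fenchel–Nielsen coordinates

Claude

*Autonomous unpublished manuscript*

**Abstract.** We express the Weil–Petersson metric through one matrix that is holomorphic in the squared lengths $\ell_j^2$ and in $q_j=\exp(-2\pi^2/\ell_j+\mathrm i\theta_j)$. Its power series in $q$ has explicit coefficients and converges on all of Teichmüller space, up to the strata where lengths vanish. Consequently the expansions of Mazzeo–Swoboda and Melrose–Zhu contain no logarithms, they converge, and their remainders are exponentially small.

## 1. Introduction

Let $\mathcal T$ be the Teichmüller space of genus $g$ surfaces with $n$ punctures, with $N=3g-3+n\ge1$. Fix a pants decomposition $c_1,\dots,c_N$, with lengths $\ell_j$ and twist angles $\theta_j$. Near the stratum $\ell_1=\dots=\ell_k=0$ write

$$g_{\rm WP}=\frac\pi2\sum_{j\le k}\Big(\frac{d\ell_j^2}{\ell_j}+\frac{\ell_j^3}{4\pi^4}\,d\theta_j^2\Big)+\eta .\tag{1}$$

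Here $\eta$ includes the metric of the stratum.

### Previous results

The leading behaviour is due to Masur [Ma], with refinements by S. Yamada and Wolpert (see [W2]). Obitsu and Wolpert [OW] found the next term. Mazzeo and Swoboda [MS] proved that, away from the crossings of the boundary divisors, $\eta$ has a complete asymptotic expansion in powers of $\ell^{1/2}$ and $\log\ell$. They left the identification of the terms open.

The strongest result I know is that of Melrose and Zhu [MZ]. For all $(g,n)$ and at all strata, they obtain an asymptotic expansion in integer powers and logarithms, twist-invariant to infinite order. They expand the short lengths in the same way in terms of $1/\log(1/|t_j|)$, where the $t_j$ are plumbing parameters. They note that an analyticity claim in [WW] would exclude logarithms from the lengths, but that its proof appears to be invalid. Neither [MS] nor [MZ] proves convergence or decides whether logarithms occur.

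There are two related lines of work. Riera [Ri] expresses pairings of length gradients exactly, as sums over double cosets. In physics, semiclassical Liouville theory has been used to derive series for the metric on $\mathcal M_{0,4}$ and $\mathcal M_{1,1}$ [HMN, F2]. Those derivations are not rigorous, but they anticipate the Gamma functions and exponentially small terms below.

### New results

Put

$$\lambda_j=\frac{\ell_j}{2\pi},\qquad u_j=\lambda_j^2,\qquad q_j=\exp\Big(-\frac{2\pi^2}{\ell_j}+\mathrm i\theta_j\Big),$$

with $q_j=0$ when $\ell_j=0$. These points $(u,q)$ lie in the closed connected set

$$\Lambda=\{(u,q)\in[0,\infty)^N\times\mathbb C^N:\ |q_j|\le e^{-\pi/\lambda_j}\text{ for all }j\}.$$

**Theorem 1.** There is a symmetric $N\times N$ matrix $B(u,q)$, holomorphic on a neighbourhood of $\Lambda$ in $\mathbb C^{2N}$, such that on all of $\mathcal T$

$$g_{\rm WP}=\frac\pi2\Big[du^{T}A\,du+(d\theta+C\,du)^{T}A^{-1}(d\theta+C\,du)\Big],\tag{2}$$

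where the real matrices $A$ and $C$ are defined by

$$A+\mathrm iC=\frac\pi2\operatorname{diag}(\lambda_j^{-3})+B(u,q).$$

The components of $d\log q+B\,du$ form a basis of the $(1,0)$-forms on $\mathcal T$.

To describe $B$, order the three ends of each pair of pants cyclically, as $a,a^+,a^-$. If the end $a$ is a puncture, set $\lambda_a=u_a=0$. If it is a side of $c_j$, write $a\in j$, denote the other side by $a^*$, and let the subscript $a$ on $\lambda,u,q,p$ mean $j$. We measure $\theta_j$ from the position in which the seams from $a$ to $a^+$ and from $a^*$ to $(a^*)^+$ have the same foot. Define

$$\log R_a=\frac1{\lambda_a}\operatorname{Im}\Big[2\log\Gamma(1+\mathrm i\lambda_a)-\sum_{\epsilon,\epsilon'=\pm1}\log\Gamma\Big(\frac{1+\mathrm i(\lambda_a+\epsilon\lambda_{a^+}+\epsilon'\lambda_{a^-})}2\Big)\Big],\tag{3}$$

using the principal branch of $\log\Gamma$. This is real analytic in $u$, also at $\lambda_a=0$, and $R_a(0)=16$. For $a\in j$ put $S_j=R_aR_{a^*}$ and $p_j=S_jq_j$. Finally put

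$$\nu_a=\frac{u_{a^+}-u_{a^-}}{1+u_a},\qquad \partial_i=\frac{\partial}{\partial u_i},\qquad \mathcal R=\mathbb Q\big[u_j,\ (u_j+m^2)^{-1}:\ j\le N,\ m\ge1\big].$$

**Theorem 2.** We have

$$B=(\partial_i\log S_j)_{ij}+\sum_{\alpha\in\mathbb N^N\setminus\{0\}}B_\alpha(u)\,p^\alpha .\tag{4}$$

The series converges absolutely and locally uniformly on a neighbourhood of $\Lambda$, in particular at every point of $\mathcal T$. Each $B_\alpha$ has entries in $\mathcal R$ and is computed in finitely many steps by formula (12). For $b\in e$, the coefficient of $p_e$ in $B_{ij}$ is

$$-\tfrac12(1+u_e)\big(\partial_i\nu_b\,\partial_j\nu_{b^*}+\partial_j\nu_b\,\partial_i\nu_{b^*}\big).\tag{5}$$

Now fix a point of the stratum where exactly $\ell_1,\dots,\ell_k$ vanish. Let $y=(\ell_j,\theta_j)_{j>k}$, with value $y^0$ at that point. The next result sharpens the main theorem of [MS] and the corresponding theorem of [MZ].

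**Corollary 3.**

(a) The tensor $\eta$ is a quadratic form in $\ell_j\,d\ell_j$, $\ell_j^3\,d\theta_j$ $(j\le k)$ and $dy$. Its coefficients are convergent power series in

$$\ell_j^2,\quad \ell_j^3,\quad q_j,\quad \bar q_j\quad(j\le k),\qquad y-y^0 .$$

They are therefore $C^\infty$ in $(\ell,\theta,y)$ up to the corner. Their asymptotic expansions at the stratum contain no logarithms or half-integer powers, do not involve $\theta_1,\dots,\theta_k$, and converge. Each coefficient differs from the sum of its expansion by $O(\sum_{j\le k}e^{-2\pi^2/\ell_j})$.

(b) Terms of this exponential size do occur. Let $k=1$, and suppose $c_1$ bounds neither a one-holed torus nor a twice-punctured disc. Then

$$\partial_{\theta_1}A_{11}=-\operatorname{Im}(\beta(y)q_1)+O(\ell_1^2|q_1|),$$

where $\beta$ is real analytic on the stratum and not identically zero. Hence $\eta$ is not real analytic in $(\ell_1,\theta_1,y)$ at any point with $\ell_1=0$.

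**Corollary 4.** Let $(t_1,\dots,t_k,z)$ be any holomorphic orbifold chart of $\overline{\mathcal M}_{g,n}$ centred at that point, in which $c_j$ is pinched along $t_j=0$. Put $s_j=1/\log(1/|t_j|)$. The following are convergent power series in $s,t,\bar t,z,\bar z$:

- the functions $\ell_j/s_j$ and $\theta_j-\arg t_j$ $(j\le k)$, and $y$;
- the coefficients of $g_{\rm WP}$ in the coframe $dt_j/t_j,\ dz$.

This settles the question about logarithms in the lengths. It also shows that, in each of finitely many charts covering $\overline{\mathcal M}_{g,n}$, the metric is definable in the o-minimal structure $\mathbb R_{\rm an,exp}$.

### Method and background

We cap each pair of pants with discs, which turns Fenchel–Nielsen gluing into plumbing with parameter exactly $q_j$. The resulting family of curves is holomorphic in $(u,q)$, even at $u=0$. An energy identity shows that the $q_j$ are local moduli at every point of $\Lambda$. This determines the complex structure of $\mathcal T$, and Wolpert's formula then gives the metric.

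The capping is infinite grafting, as in [Mo]. The hypergeometric description in Lemma 6 comes from [HJ, F1]; we include a proof, which also fixes the branch in (3). The energy argument is modelled on Scannell–Wolf [SW]. Some such argument is needed, since general plumbing parameters need not be local coordinates [Hi]. The iteration in Section 5 is a standard sewing technique (compare [Ya]).

Besides the collar lemma [Bu] and Gauss's connection formula, we use three standard facts.

**(I)** Fenchel–Nielsen coordinates are real-analytic coordinates on $\mathcal T$ and on each stratum. The Kähler form of $g_{\rm WP}$ is $\omega=\pm\frac1{4\pi}\sum\ell_j\,d\ell_j\wedge d\theta_j=\pm\frac\pi2\sum du_j\wedge d\theta_j$, the sign depending on the direction of twisting [W1, W2]. This fixes our normalization.

**(II)** If a Beltrami coefficient on the sphere depends holomorphically on parameters, with values in the open unit ball of $L^\infty$, then the normalized solution at each point is holomorphic in the parameters [AB].

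**(III)** A stable pointed curve with $k$ nodes has a Kuranishi family over a smooth $N$-dimensional base with coordinates $(t_1,\dots,t_k,z)$. Near the $j$th node it has the form $vv^*=t_j$. Every deformation is locally a holomorphic pullback of this family, which is also a Kuranishi family for nearby fibres. The locus $t=0$ is the Kuranishi space of the pointed normalization [ACG, Ch. XI].

## 2. Capped pairs of pants

In this section $u=(\lambda_a^2)\in[0,\infty)^3$. Let $P(u)$ be the oriented hyperbolic pair of pants with boundary lengths $2\pi\lambda_a$. Length zero means a cusp, and formulas are then read as limits. The surface $P(u)$ is the convex core of a complete surface $\mathbb H/\Gamma_u$.

The cyclic cover belonging to the end $a$ is the annulus $e^{-\pi/\lambda_a}<|\zeta_a|<1$ with metric

$$\frac{\lambda_a|dw|}{\sin(\lambda_ah)},\qquad \zeta_a=e^{\mathrm iw},\quad h=\operatorname{Im}w.\tag{6}$$

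The closed geodesic is $|\zeta_a|=r_a:=e^{-\pi/(2\lambda_a)}$. Normalize $\zeta_a$ so that $P(u)$ lies on the side $|\zeta_a|>r_a$, and $\zeta_a>0$ on the seam to $a^+$. By the collar lemma, the half-collars $r_a<|\zeta_a|<\hat r_a$ embed disjointly in $P(u)$, where

$$\hat r_a=\exp\big(-\lambda_a^{-1}\arctan\sinh\pi\lambda_a\big).$$

Both radii are continuous in $\lambda_a\ge0$, and $r_a<\hat r_a$.

Filling in the discs $|\zeta_a|\le r_a$ gives a Riemann sphere $\hat P(u)$ with three marked points. Let $x_a$ be its coordinate with values $0,1,\infty$ at $a,a^+,a^-$. The three coordinates $x_a$ are related by fixed Möbius maps. On $|\zeta_a|<\hat r_a$ write $x_a=\phi_a(\zeta_a;u)$.

**Lemma 5.** Fix $u^0\in[0,\infty)^3$ and radii $\sigma_a\in(r_a(u^0),\hat r_a(u^0))$. There is a neighbourhood $W$ of $u^0$ in $\mathbb C^3$ such that each $\phi_a$ extends holomorphically to $\{|\zeta|<\sigma_a\}\times W$. For $u\in W$, the extensions define disjoint coordinate discs centred at the three marked points.

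*Proof.* **Step 1: the group and the strip coordinates are analytic in $u$.** View $\mathbb H$ as the hyperboloid in $\mathbb R^{2,1}$. The surface $\mathbb H/\Gamma_u$ is the double of a region bounded by three geodesics. Their inward unit normals $e_a$ satisfy

$$\langle e_{a^+},e_{a^-}\rangle=-\cosh\pi\lambda_a .$$

The Gram matrix is entire in $u$ and has determinant at most $-4$ at $u^0$. So the basis $(e_a)$ can be chosen real analytic in $u$ on a full neighbourhood of $u^0$ in $\mathbb R^3$. Each group element $\gamma_u$ is a product of the corresponding reflections, and so is analytic in $u$.

Let $\Psi_{a,u}$ be the isometry from the strip $0<h<\pi/\lambda_a$ to $\mathbb H$ that lifts the coordinate $w$ and takes the lines $\operatorname{Re}w=0,\pi$ to the two sides adjacent to $a$. We claim that $\Psi_{a,u}(w)$ is analytic in $(w,u)$, also at $\lambda_a=0$.

The map $w\mapsto\frac2{\lambda_a}\tanh\frac{\lambda_aw}2$ is an isometry onto the upper half-plane, which we identify with $\mathbb H$, and it is analytic in $(w,u_a)$. Hence the inward unit normals $e'_\pm$ of the images of the two lines are analytic in $u_a$. The map $\Psi_{a,u}$ is this map followed by the unique orientation-preserving isometry taking $e'_\pm$ to $e_{a^\pm}$.

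At $u^0$, let $e'$ be the preimage of $e_a$ under that isometry. Since $(e',e'_+,e'_-)$ is a basis, the implicit function theorem continues $e'$ analytically so that this basis has the same Gram matrix as $(e_a,e_{a^+},e_{a^-})$. The isometry is the linear map between the two bases. This proves the claim.

**Step 2: comparison maps.** Choose $\sigma'_a\in(r_a(u^0),\sigma_a)$, and let $K=P(u^0)\setminus\bigcup_a\{|\zeta_a|<\sigma'_a\}$. Cover $K$ by the three open half-collars and finitely many small discs that miss the sets $|\zeta_a|\le\sigma_a$.

On the preimage in $\mathbb H$ of each set of this cover, define a map to $\mathbb H$ that is equivariant for $\gamma_{u^0}\mapsto\gamma_u$. On one lift of a half-collar take $\Psi_{a,u}\Psi_{a,u^0}^{-1}$, and on one lift of a disc take the identity. Average these maps in $\mathbb R^{2,1}$ with a fixed partition of unity, and project radially to $\mathbb H$. The result is equivariant and is the identity at $u^0$. On a compact fundamental domain for $K$, it is real analytic in $u$ with values in $C^1$.

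For $u\in[0,\infty)^3$ near $u^0$ it descends to an orientation-preserving immersion $K\to\mathbb H/\Gamma_u$. The image lies in $P(u)$. Indeed, the fundamental domain lies in the interior of the convex hull of finitely many hyperbolic fixed points, and these move continuously.

On $\sigma_a'\le|\zeta_a|\le\sigma_a$ the immersion is the identity in the coordinate $\zeta_a$. Extend it by the identity over the discs. We get a local diffeomorphism of spheres $\hat P(u^0)\to\hat P(u)$, hence a diffeomorphism.

**Step 3: complexification.** The Beltrami coefficient $\mu_u$ of this diffeomorphism vanishes on the discs $|\zeta_a|<\sigma_a$. It is a convergent power series in $u-u^0$ with values in $L^\infty$, and $\mu_{u^0}=0$. Use this series for complex $u$, and let $F_u$ be the self-map of $\hat P(u^0)$ with coefficient $\mu_u$ that fixes the marked points.

The map $x_a\circ F_u\circ\zeta_a^{-1}$ is holomorphic in $\zeta$, and in $u$ by (II), so it is jointly holomorphic. For $u\in[0,\infty)^3$ it equals $\phi_a(\cdot\,;u)$, by uniqueness of normalized solutions. The discs stay embedded and disjoint because $F_u$ is a homeomorphism. ∎

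**Lemma 6.** We have $\phi_a'(0;u)=R_a$. The coordinate $\xi_a=R_a\zeta_a$ has an expansion

$$\xi_a=x_a+\tfrac12(1+\nu_a)x_a^2+\cdots$$

with coefficients in $\mathcal R$. It is determined by the following equation, in which $x=x_a$ and braces denote the Schwarzian derivative:

$$\frac{1+u_a}2\Big(\frac{\xi_a'}{\xi_a}\Big)^2+\{\xi_a,x\}=Q(x):=\frac{1+u_a}{2x^2}+\frac{1+u_{a^+}}{2(1-x)^2}+\frac{1+u_a+u_{a^+}-u_{a^-}}{2x(1-x)}.\tag{7}$$

*Proof.* Near an end $b$, the developing map $D$ of $P(u)$ is a Möbius function of $\zeta_b^{-\mathrm i\lambda_b}$, or of $\log\zeta_b$ at a cusp. So $\{D,\zeta_b\}=(1+u_b)/(2\zeta_b^2)$. Thus $\{D,x\}\,dx^2$ extends to the sphere with three double poles having these leading coefficients. This forces $\{D,x\}=Q$, and the chain rule gives (7) for every constant multiple of $\zeta_a$.

Take the multiple with leading term $x$. Its coefficient of $x^{m+1}$ first enters (7) at order $x^{m-2}$, with the factor $m(m^2+u_a)$. This gives the assertions about the coefficients.

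It remains to compute $R=\phi_a'(0;u)$. The reflection of $P(u)$ extends to $x\mapsto\bar x$, and the seam from $a$ to $a^+$ extends to the interval $(0,1)$. Hence $R>0$.

Assume that $\lambda=\lambda_a$ and $\lambda_\pm=\lambda_{a^\pm}$ are positive. For $\epsilon=\pm1$, the equation $\psi''+\frac12Q\psi=0$ has the solution

$$\psi_\epsilon=x^{\frac{1+\mathrm i\epsilon\lambda}2}(1-x)^{\frac{1+\mathrm i\lambda_+}2}\,{}_2F_1\Big(\tfrac{1+\mathrm i(\epsilon\lambda+\lambda_++\lambda_-)}2,\tfrac{1+\mathrm i(\epsilon\lambda+\lambda_+-\lambda_-)}2;1+\mathrm i\epsilon\lambda;x\Big).$$

Take $D=e^{\lambda w}=\zeta_a^{-\mathrm i\lambda}$, which develops $P(u)$ into the upper half-plane. Comparing monodromy and leading terms at $0$ gives $D=R^{\mathrm i\lambda}\psi_{-1}/\psi_1$ along $(0,1)$.

Let $\chi,\chi'$ be the normalized Frobenius solutions at $1$, with exponents $(1\pm\mathrm i\lambda_+)/2$. Gauss's formula gives $\psi_\epsilon=d_\epsilon\chi+d'_\epsilon\chi'$, where

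$$d_\epsilon=\frac{\Gamma(1+\mathrm i\epsilon\lambda)\,\Gamma(-\mathrm i\lambda_+)}{\prod_\pm\Gamma\big(\frac12+\frac{\mathrm i}2(\epsilon\lambda-\lambda_+\pm\lambda_-)\big)}.$$

The holonomy around $a^+$ rescales $\chi/\chi'$, so it fixes $R^{\mathrm i\lambda}d_{-1}/d_1$. It is a hyperbolic element of $\mathrm{PSL}_2(\mathbb R)$, so this fixed point is real. By (3), this says that $\lambda(\log R-\log R_a)\in\pi\mathbb Z$.

By Lemma 5, $\log R-\log R_a$ is continuous on $[0,\infty)^3$. The integer is therefore constant, and letting $\lambda\to0$ shows that it is zero. Continuity gives $R=R_a$ everywhere. ∎

## 3. The plumbing family

Fix $(u^0,q^0)\in\Lambda$. For each $j$, choose one radius $\sigma_j$ as in Lemma 5 for both sides $a,a^*$ of $c_j$. Then $|q_j^0|\le r_a(u^0)^2<\sigma_j^2$.

For $(u,q)\in\mathbb C^{2N}$ near $(u^0,q^0)$, take one sphere for each pair of pants, with the coordinate discs of Lemma 5. For $a\in j$, remove the disc $|\zeta_a|\le|q_j|/\sigma_j$. Then glue in the necks

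$$\{\zeta_a\zeta_{a^*}=q_j,\ \ |\zeta_a|,|\zeta_{a^*}|<\sigma_j\}.$$

Equivalently, $\xi_a\xi_{a^*}=p_j$. This gives a holomorphic family $X(u,q)$ of stable $n$-pointed curves with smooth total space. Its germ does not depend on the radii, and the holomorphic extension in $u$ is unique.

Suppose $u$ is real and nonnegative and $|q_j|=e^{-\pi/\lambda_j}$ for all $j$. When $\lambda_j>0$, the gluing sends $h$ to $\pi/\lambda_j-h$. It therefore preserves the metric (6) and identifies the boundary geodesics, with twist angle $\arg q_j$. Thus **$X(u,q)$ is the possibly noded hyperbolic surface with Fenchel–Nielsen coordinates $(\ell,\theta)$**. This fixes our direction of twisting, which is the same for all $j$.

Return to an arbitrary point of $\Lambda$, and number the curves so that $q_j^0=0$ exactly for $j\le k$. Let $\Phi=(t,z)$ be the holomorphic map to the Kuranishi space given by (III). The function $t_j$ vanishes exactly on $q_j=0$. It vanishes to first order, since otherwise the total space $vv^*=t_j(u,q)$ would be singular. Hence

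$$t_j=q_j\,e^{H_j(u,q)}\qquad(j\le k)\tag{8}$$

with $H_j$ holomorphic.

We now describe a vector $(\dot u,\dot q)\in\ker d\Phi$ at $(u^0,q^0)$. By (8), $\dot q_j=0$ for $j\le k$. By (III), the Kodaira–Spencer class of the pointed normalization vanishes on this vector. So the vector has a holomorphic lift along the normalized fibre, tangent to the marked sections.

Trivialize each sphere by a coordinate $x_a$. On the sphere of the pants $P$, the lift is $(\dot u,\dot q)+V_P$. Here $V_P$ is a holomorphic vector field outside the removed discs, vanishing at marked points and nodes. The derivative of $\log\xi_a$ along the lift is

$$U_a=V_P(\log\xi_a)+Y_a,\qquad Y_a=\sum_i\dot u_i\,\partial_i\log\xi_a\big|_{x_a}=\sum_{l\ge1}Y_{a,l}\,\xi_a^l .$$

Write $U_a=\sum_{m\in\mathbb Z}U_{a,m}\xi_a^m$. For $a\in j$ with $j>k$, differentiating $\xi_a\xi_{a^*}=p_j$ gives $U_a+U_{a^*}=\dot p_j/p_j$. In terms of coefficients,

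$$U_{a,-m}=-p_j^m\,U_{a^*,m}\quad(m\ge1),\qquad U_{a,0}+U_{a^*,0}=\dot p_j/p_j.\tag{9}$$

At marked points and nodes, $U_{a,-m}=0$ for $m\ge1$.

**Proposition 7.** The matrix $\partial\Phi/\partial q$ is invertible at every point of $\Lambda$.

*Proof.* Let $(0,\dot q)\in\ker d\Phi$, so that $Y_a=0$. Near the end $a$ write

$$V_P=\sum_m v_{a,m}\,\zeta_a^{m+1}\partial_{\zeta_a}.$$

For $m\ge1$ we have $v_{a,-m}=-q_a^m v_{a^*,m}$ by (9), and this also holds at nodes. At marked points $v_{a,-m}=0$. The field $V_P$ is holomorphic on a neighbourhood of the hyperbolic pants $P$, because $|q_j|/\sigma_j<r_a$ whenever $a\in j$ and $\lambda_j>0$.

In a local coordinate $w$, write the hyperbolic metric as $\rho|dw|$ and $V_P=V\partial_w$. The divergence $f=\rho^{-2}\partial_w(\rho^2V)$ is a globally defined function on $P$. Since $4\partial_w\partial_{\bar w}\log\rho=\rho^2$, we get

$$\partial_{\bar w}f=\tfrac12\rho^2V,\qquad \Delta f:=4\rho^{-2}\partial_w\partial_{\bar w}f=2f.\tag{10}$$

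In the coordinate of (6),

$$f=\sum_m v_{a,m}\big(m+\lambda_a\cot\lambda_ah\big)e^{\mathrm imw}.$$

On a boundary geodesic we have $\lambda_ah=\pi/2$, and $\partial_h$ points outward. There

$$f=\sum_m m\,v_{a,m}e^{\mathrm imw},\qquad \partial_hf=-\sum_m(m^2+u_a)\,v_{a,m}e^{\mathrm imw}.$$

At a cusp there are no negative modes. So $f=O(h^{-1})$ and $\partial_hf=O(h^{-2})$, and the cusp contributes nothing to Green's formula.

Apply Green's formula, sum over the pants, and substitute the relation for the negative modes:

$$\begin{aligned}\sum_P\int_P\big(|\nabla f|^2+2|f|^2\big)&=-2\pi\sum_{a:\lambda_a>0}\ \sum_{m\in\mathbb Z}m(m^2+u_a)|v_{a,m}|^2r_a^{2m}\\&=-2\pi\sum_{a:\lambda_a>0}\ \sum_{m\ge1}m(m^2+u_a)|v_{a,m}|^2\big(r_a^{2m}-|q_a|^{2m}r_a^{-2m}\big).\end{aligned}$$

On $\Lambda$ we have $|q_a|\le r_a^2$, so the right side is at most zero. Hence $f=0$, and $V_P=0$ by (10). Now (9) gives $\dot q_j=0$ for $j>k$ as well. ∎

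## 4. Proof of Theorem 1

By Proposition 7, near a point of $\Lambda$ the fibres of $\Phi$ are graphs over $u$. Along them $dq=-\tilde B\,du$, where $\tilde B=(\partial_q\Phi)^{-1}\partial_u\Phi$ is holomorphic.

By (8), for $j\le k$ the hypersurface $q_j=0$ is a union of fibres, so the $j$th row of $\tilde B$ vanishes on it. For $j>k$ the function $q_j$ is a unit. Thus $\tilde B_{ji}=q_jB_{ji}$ with $B$ holomorphic, and

$$d\Phi=\sum_j\frac{\partial\Phi}{\partial q_j}\,q_j\vartheta_j,\qquad \vartheta_j=\frac{dq_j}{q_j}+\sum_iB_{ji}\,du_i.\tag{11}$$

The matrix $B$ is determined by $\ker d\Phi$, which is the kernel of the Kodaira–Spencer map of $X(u,q)$. Its germs at the points of $\Lambda$ are therefore independent of all choices. They define a holomorphic matrix on a connected neighbourhood of $\Lambda$.

Now restrict to $\mathcal T$. Since $X(u,q)$ is the surface with coordinates $(\ell,\theta)$, the map $\Phi$ restricts to a local holomorphic chart of $\mathcal T$. By (11), the $\vartheta_j$ form a basis of the $(1,0)$-forms. From $\log q_j=-\pi u_j^{-1/2}+\mathrm i\theta_j$ we get

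$$\vartheta=(A+\mathrm iC)\,du+\mathrm i\,d\theta,\qquad \operatorname{Re}\vartheta=A\,du,\qquad \operatorname{Im}\vartheta=d\theta+C\,du .$$

The real and imaginary parts form a real coframe, so $A$ is invertible.

The form $\omega=\pm\frac\pi2\sum du_j\wedge d\theta_j$ has type $(1,1)$. It therefore vanishes on $T^{0,1}\mathcal T$, which is the graph $d\theta=\mathrm i(A+\mathrm iC)\,du$. This says that $A+\mathrm iC$ is symmetric. Consequently

$$\omega=\pm\frac\pi2\sum_{i,j}(A^{-1})_{ij}\operatorname{Re}\vartheta_i\wedge\operatorname{Im}\vartheta_j,$$

and the associated metric is

$$g_{\rm WP}=\pm\frac\pi2\sum_{i,j}(A^{-1})_{ij}\big(\operatorname{Re}\vartheta_i\operatorname{Re}\vartheta_j+\operatorname{Im}\vartheta_i\operatorname{Im}\vartheta_j\big).$$

Since $B$ is bounded near $(0,0)$, the matrix $A$ is positive definite when all lengths are small. So the sign is $+$, which proves (2).

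Finally, the image of $\mathcal T$ is locally the real locus of the holomorphic coordinates $u_j$ and $-\mathrm i(\log q_j+\pi u_j^{-1/2})$. The matrix $B-B^T$ vanishes there, hence identically. ∎

## 5. Proof of Theorem 2

**Convergence.** For $u^0\in[0,\infty)^N$, the fibre of $\Lambda$ over $u^0$ is a compact, possibly degenerate, polydisc. By Theorem 1, $B$ is holomorphic on the product of a neighbourhood of $u^0$ with a strictly larger open polydisc. Its Taylor series in $q$ converges absolutely and locally uniformly there. It therefore suffices to identify the coefficients for fixed $u\in(0,\infty)^N$, using small $p$ with nonzero entries.

**The recursion.** Put $B'_{ji}=B_{ji}-\partial_i\log S_j$, so that $\vartheta=d\log p+B'du$. Given $\dot u$, the vector with $\dot p_j/p_j=-(B'\dot u)_j$ lies in $\ker d\Phi$. It gives fields $V_P$ satisfying (9).

For an end $b$ and $m\ge1$, put $x=x_b$. Let $F_{b,m}(x)$ be the principal part at $x=0$ of

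$$\frac{\xi_b^{-m}}{x(1-x)\,\partial_x\log\xi_b},$$

and let $E_{b,m}=F_{b,m}(x)\,x(1-x)\,\partial_x$. This vector field is holomorphic away from $b$ and vanishes at $b^\pm$. For ends $a,b$ of the same pants, define numbers $G_{al,bm}$ by

$$E_{b,m}(\log\xi_a)=\delta_{ab}\,\xi_a^{-m}+\sum_{l\ge0}G_{al,bm}\,\xi_a^l .$$

Set $G_{al,bm}=0$ for ends of different pants. By Lemma 6, all $G_{al,bm}$ lie in $\mathcal R$. The $Y_{a,l}$ are linear in $\dot u$ with coefficients in $\mathcal R$.

Let $G$ be the matrix of entries with $l\ge1$, and $G_0$ the matrix of entries with $l=0$. On sequences $U_+=(U_{a,l})_{l\ge1}$ define

$$(\mathsf PU_+)_{b,m}=p_b^m\,U_{b^*,m},$$

with value zero when $b$ is a puncture. Then (9) gives $U_{b,-m}=-(\mathsf PU_+)_{b,m}$.

Choose $r>0$ so that the discs $|\xi_a|\le2r$ lie inside the coordinate discs. By Cauchy's formula on $|\xi_b|=2r$, the regular part discarded in defining $F_{b,m}$ is $O(r^{-m})$ on $|\xi_b|\le r$. By the maximum principle, $F_{b,m}=O(r^{-m})$ outside that disc. Cauchy's estimates then give

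$$|G_{al,bm}|\le c\,r^{-l-m},$$

with $c$ independent of $l$ and $m$.

Let $\max_j|p_j|\le\varepsilon r^2$ with $\varepsilon$ small. The norm $\|U_+\|=\sup r^l|U_{a,l}|$ is finite, and $|U_{b,-m}|\le(\varepsilon r)^m\|U_+\|$. So the series $\sum_{b,m}U_{b,-m}E_{b,m}$, taken over the ends of $P$, converges outside the discs $|\xi_b|\le\varepsilon r$. Its difference from $V_P$ extends to a holomorphic vector field on the sphere with three zeros, and so vanishes. Comparing coefficients gives

$$U_+=Y-G\mathsf PU_+,\qquad U_{a,0}=-(G_0\mathsf PU_+)_a .$$

The operator $G\mathsf P$ has norm at most $3c\varepsilon/(1-\varepsilon)$, which is less than $1$ for small $\varepsilon$. Solving for $U_+$ and using the second equation of (9), we obtain

$$(B'\dot u)_j=\sum_{a\in j}\ \sum_{d\ge0}\big(G_0\mathsf P(-G\mathsf P)^dY\big)_a.\tag{12}$$

Each factor $\mathsf P$ contributes some $p_b^m$ with $m\ge1$. Thus (12) has no constant term, and each monomial $p^\alpha$ receives finitely many contributions, all with coefficients in $\mathcal R$. This proves (4).

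**The linear term.** We have $E_{b,1}=(1-x_b)\partial_{x_b}$. Lemma 6 gives

$$G_{b0,b1}=\nu_b,\qquad G_{b^+0,b1}=-1,\qquad G_{b^-0,b1}=1,\qquad Y_{b,1}=\tfrac12\sum_i\dot u_i\,\partial_i\nu_b .$$

Comparing with the definition of $\nu_b$ shows that $\sum_{a\in j}G_{a0,b1}=-(1+u_b)\,\partial_j\nu_b$. The coefficient of $p_e$ in (12) is $\sum_{b\in e}\sum_{a\in j}G_{a0,b1}Y_{b^*,1}$, which gives (5). ∎

**Example.** For the once-punctured torus,

$$A+\mathrm iC=\frac{\pi}{2\lambda^3}+2\,\partial_u\log R+\frac{R^2q}{(1+u)^3}+O(q^2),\qquad \log R=\frac2\lambda\arg\frac{\Gamma(1+\mathrm i\lambda)}{\Gamma(\frac12+\mathrm i\lambda)}.$$

## 6. The boundary expansions

### Proof of Corollary 3

(a) Let $\mathcal O$ be the ring of convergent power series in the listed variables. Split the indices into $I=\{1,\dots,k\}$ and $J=\{k+1,\dots,N\}$, and put $L=\operatorname{diag}(2\lambda_j^3/\pi)_{j\in I}$. By Theorem 1, $A_{II}=L^{-1}+Z$, where $Z$, $C$ and the other blocks of $A$ have entries in $\mathcal O$. Thus

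$$A_{II}^{-1}=(1+LZ)^{-1}L=L-LZ(1+LZ)^{-1}L.\tag{13}$$

We claim that $A_{JJ}$ is invertible on the stratum. There $u_j=q_j=0$ for $j\in I$, so (11) expresses $dz$ through the forms $\vartheta_j$ with $j\in J$. By (I), $y\mapsto z$ is a local diffeomorphism. These forms and their conjugates therefore make up a coframe of the stratum. Their real parts are $A_{JJ}\,du_J$, which proves the claim.

By (13), the Schur complement $\Sigma=A_{JJ}-A_{JI}A_{II}^{-1}A_{IJ}$ equals $A_{JJ}$ on the stratum. So $\Sigma^{-1}$ has entries in $\mathcal O$. With $v=d\theta+C\,du$,

$$v^TA^{-1}v=v_I^TA_{II}^{-1}v_I+\big(v_J-A_{JI}A_{II}^{-1}v_I\big)^T\Sigma^{-1}\big(v_J-A_{JI}A_{II}^{-1}v_I\big).$$

Insert this and (13) into (2). The result is

$$\tfrac\pi2\big(du_I^TL^{-1}du_I+d\theta_I^TL\,d\theta_I\big)$$

plus a quadratic form in $du$, $L\,d\theta_I$ and $d\theta_J$ with coefficients in $\mathcal O$. The displayed term is exactly the model in (1). This proves the first assertion.

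The functions $q_j$ are smooth in $(\ell_j,\theta_j)$ and vanish to infinite order at $\ell_j=0$. The asymptotic expansion is therefore obtained by setting $q_j=\bar q_j=0$ for $j\le k$. The remaining assertions follow.

(b) Let $\beta$ be the restriction of $\partial B_{11}/\partial q_1$ to the stratum. It is real analytic in $y\in(\mathbb R_+\times\mathbb R)^{N-1}$. The stated formula follows from $\partial_{\theta_1}B=\mathrm iq_1\partial_{q_1}B$.

Let $a\in1$. When the remaining lengths are small, (5) gives

$$\beta=-S_1\,\partial_1\nu_a\,\partial_1\nu_{a^*}\big|_{u_1=0}+O\Big(\sum_{j>1}|q_j|\Big).$$

If $a$ and $a^*$ belong to the same pants, with third end $b$, the product of derivatives is $-(1+u_b)^2$. Otherwise it is

$$(u_{a^+}-u_{a^-})(u_{(a^*)^+}-u_{(a^*)^-}).$$

A factor vanishes identically only if its two ends are both punctures or are the two sides of one curve. These are the excluded cases. So the product is a nonzero polynomial. Along a generic ray $u\to0$ it dominates the exponentially small error, and hence $\beta\not\equiv0$.

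Suppose $\eta$ were real analytic at a point with $\ell_1=0$. Near that point it would equal the sum of its expansion, and so be independent of $\theta_1$. The same would hold for $A$, since $g_{\rm WP}(\partial_{\theta_i},\partial_{\theta_j})=\frac\pi2(A^{-1})_{ij}$. Then $\beta$ would vanish on an open set, a contradiction. ∎

### Proof of Corollary 4

Equation (8) holds in any chart as in the statement, because a change of such charts multiplies each $t_j$ by a unit.

Treat $\ell_j\in\mathbb R$ and $q_j\in\mathbb C$ $(j\le k)$, together with $y$, as independent variables near $(0,0,y^0)$. Consider the real-analytic map $(\ell,q,y)\mapsto(s,t,z)$ given by

$$s_j=\frac{\ell_j}{2\pi^2-\ell_j\operatorname{Re}H_j},\qquad (t,z)=\Phi(u,q).$$

At the base point $ds_j=d\ell_j/(2\pi^2)$ and $dt_j=e^{H_j}dq_j$, and $\partial z/\partial y$ is invertible by (I). So the map has a real-analytic local inverse.

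By (8), for $\ell_j>0$ the equation $|q_j|=e^{-2\pi^2/\ell_j}$ is equivalent to $s_j=1/\log(1/|t_j|)$. On this locus the inverse therefore returns the Fenchel–Nielsen coordinates of the curve $(t,z)$. Thus $\ell_j$, $q_j$, $y$ and $H_j$ belong to the ring $\mathcal A$ of convergent power series in $s,t,\bar t,z,\bar z$. So do

$$\frac{\ell_j}{s_j}=\frac{2\pi^2}{1+s_j\operatorname{Re}H_j},\qquad \theta_j-\arg t_j=-\operatorname{Im}H_j .$$

Since $t_j\partial_{t_j}s_j=s_j^2/2$, the ring $\mathcal A$ is preserved by $t_j\partial_{t_j}$, $\partial_z$ and their conjugates. Hence $\omega=\frac\pi2\sum du_j\wedge d\theta_j$ has coefficients in $\mathcal A$ with respect to $dt_j/t_j$, $dz$ and their conjugates. Up to a constant factor, these are the Hermitian coefficients of $g_{\rm WP}$. ∎
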